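\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\p}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\sr}{\mathsf r}

\title{Blow-up of the density for the free surface compressible Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the free surface compressible Navier-Stokes system whose density blows up in finite time. The flow is planar, the viscosities $\mu,\lambda$ are constant, and there is no force, no surface tension and no vacuum. The Mach number is arbitrary. For the pressure law $\rho^\gamma$, we only require $\nu=2\mu\gamma/(2\mu+\lambda)$ to be smaller than an absolute constant. At the blow-up time the surface is still a graph, and it has a cusp of the form $|x_1|^{2/(3-\nu)}$. The main difficulty is to prove that the unbounded pressure keeps the two sides of this cusp apart.
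\end{abstract}
\maketitle

\section{Introduction}

We study a barotropic viscous fluid filling the layer $\Omega_t=\{-1<x_2<h(t,x_1)\}$. Its density $\rho$ and its velocity $u$ solve
\begin{equation}\label{CNS}
\left\{\begin{array}{l}
\p_t\rho+\div(\rho u)=0,\\[2pt]
\rho(\p_tu+u\cdot\nabla u)-\div\mathcal Lu+\varepsilon^{-2}\nabla\rho^\gamma=0,
\end{array}\right.
\qquad \mathcal Lu=2\mu Su+\lambda\div u\,\mathrm{Id}.
\end{equation}
Here $Su$ is the symmetric part of $\nabla u$, the viscosities $\mu>0$ and $\lambda\ge0$ are constant, $\gamma\geq1$, and $\varepsilon>0$ is the Mach number. With $\mathbf N=(-\p_{x_1}h,1)$, the conditions on the free surface are
\begin{equation}\label{top}
\p_th=u\cdot\mathbf N,\qquad \mathcal Lu\,\mathbf N=\varepsilon^{-2}(\rho^\gamma-1)\mathbf N .
\end{equation}
On the bottom we impose either the slip or the no-slip condition:
\begin{equation}\label{bottom}
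u_2=\p_{x_2}u_1=0\qquad\text{or}\qquad u=0 .
\end{equation}

Smooth solutions exist for a short time \cite{Ta,SV,EBS}. For the three-dimensional system with a slip bottom, Masmoudi, Rousset and Sun \cite{MRS} proved regularity estimates on a time interval independent of $\varepsilon$ and deduced the incompressible limit. The delicate point in their work is the regularity of the surface. The aim of this paper is to show that this regularity can be lost in finite time, for every Mach number, and that the density then becomes infinite.

Few singularities are known for the compressible Navier-Stokes system. One group of results, starting with Xin \cite{Xin}, relies on the presence of vacuum. Away from vacuum, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed imploding solutions in dimension three, see also \cite{BCG,CGSS}. These solutions follow a self-similar solution of the Euler system, the viscosity is a perturbation, and the velocity is unbounded. In dimension two the known results for large data without vacuum point to regularity: solutions are global if $\lambda$ grows fast enough with $\rho$ \cite{VK}, or if $\lambda$ is a constant which is large in terms of the data \cite{DM}. We know of no earlier example of density blow-up for the unforced two-dimensional system with constant viscosities and smooth data bounded away from vacuum.

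For incompressible viscous fluids with a free surface, splash singularities were constructed in \cite{CCFGG,CS}, and in \cite{GG} with surface tension. In a splash the surface touches itself while the solution stays locally smooth. When inertia, compressibility and surface tension are all neglected, planar Stokes flows can be computed by conformal mapping \cite{Hop,CHK}, and Howison and Richardson \cite{HR} found explicit solutions, driven by a sink, which form a cusp in finite time. See \cite{JM,BEF} for the physics of viscous cusps. These explicit solutions are the starting point of our construction. We shall see that compressibility is not a small perturbation of them: it changes the exponent of the cusp, and it decides whether the cusp is reached before the surface touches itself.

\subsection{Reformulation of the system in a fixed domain}
Set
\[
\theta=\frac{2\mu}{2\mu+\lambda},\qquad \nu=\gamma\theta,\qquad k=1-\frac\theta2 .
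\]
Let $L\geq10$ be an integer. We use the complex variable $z=-L(x_1+ix_2)$ and the time unit $2\mu\varepsilon^2$. The fluid now lies above the free surface and below the wall $\Im z=L$. With $D_t=\p_t+u\cdot\nabla$ and $\sr=(2\mu\varepsilon L)^{-2}$, the system becomes
\begin{equation}\label{sys}
\begin{gathered}
D_t\rho=-\rho\div u,\qquad F:=\sr\rho D_tu=\div\Sigma,\\
\Sigma=Su+\big((\theta^{-1}-1)\div u-P\big)\mathrm{Id},\qquad P=\rho^\gamma-1,
\end{gathered}
\end{equation}
with $\Sigma\mathbf n=0$ on the free surface. Vectors are identified with complex numbers. All our solutions are $2\pi$-periodic in $\Re z$ and symmetric under $z\mapsto-\bar z$.

We use two systems of coordinates. The first is conformal. Let $w(t,\cdot)$ be the Riemann map from $\{\xi=x+iy,\ y>0\}$ onto the whole region above the surface, such that $w-\xi$ is periodic and bounded and $w(-\bar\xi)=-\overline{w(\xi)}$. We take $x\in[-\pi,\pi]$ and write
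\begin{equation}\label{defa}
w'=\sum_{n\geq0}c_ne^{in\xi}\quad(c_0=1,\ c_n\in\mathbb R),\qquad \kappa=iw''(0),\qquad a=\frac{w'(0)}\kappa .
\end{equation}
The point $w(0)$ is called the tip. The curvature there has modulus $1/(\kappa a^2)$, so the singularity corresponds to $a=0$.

The second system is Lagrangian. We use labels $X=(X_1,X_2)$ in a periodic strip $\cS$, specified in Section 2, in which $X_2=0$ is the free surface and $dX$ is the mass measure. The position of a particle is $\eta(t,X)$ and its velocity is $v=\p_t\eta$, so that $J:=\det\nabla_X\eta=1/\rho$.

A function on the fluid is viewed as a function of $z$, $\xi$ or $X$, as convenient. We write $\nabla=\nabla_z$ and $\p_j=\p/\p X_j$. Dots denote time derivatives, at fixed $X$ for $v,x,y$ and at fixed $\xi$ for $w$.

\subsection{Conormal spaces and notations}
We introduce two weights and one conormal vector field:
\[
R^2=4\sin^2(x/2)+(y+a)^2,\qquad \omega^2=4\sin^2(X_1/2)+a^2,\qquad Z=\omega\p_1 .
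\]
The small parameter of the construction is $a_0=a(0)$. The symbols $\lesssim$ and $\approx$ allow constants that depend on $\gamma,\theta,\sr,L$ and on the number of derivatives, but not on $a_0$, on time, or on a frequency $n$. A constant that depends on none of the parameters is called absolute. We write
\[
A\preceq B\quad\text{if}\quad A\leq C_\delta\,a(t)^{-\delta}B\ \text{ for every }\delta>0,
\qquad f=\cO(\varpi)\quad\text{if}\quad |Z^jf|\preceq\varpi\ \text{ for every }j\geq 0 .
\]
A function $f$ is \emph{tempered} if there is an exponent $M$, independent of $j$, such that $\|Z^jf\|_{C^{1/4}}\leq C_ja^{-M}$ for every $j$. Each estimate is asserted for $a_0$ small enough, depending on $j$ and $\delta$. Only finitely many of them are used in the end.

\subsection{Main result}
\begin{thm}[Blow-up]\label{main}
There is an absolute constant $\nu_0>0$ with the following property. Let $\mu,\varepsilon>0$, $\lambda\ge0$ and $\gamma\geq1$ be such that $\nu\leq\nu_0$, and let $\delta>0$. Then there are $T^*\in(0,\delta)$ and a solution $(\rho,u,h)$ of \eqref{CNS}--\eqref{bottom}, $2\pi$-periodic in $x_1$ and $C^\infty$ up to the boundary for $0\leq t<T^*$, such that
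\[
\rho|_{t=0}=1,\qquad \rho\geq\tfrac12,\qquad |u|+|h|\leq\delta,
\]
and such that the following holds as $t\to T^*$, for some $C_1,C_2>0$.
\begin{enumerate}
\item The density blows up: $\rho(t,0,h(t,0))\sim C_1(T^*-t)^{-\theta}$ and $\|\rho(t)\|_{L^\infty}\asymp(T^*-t)^{-\theta}$.
\item The velocity gradient and the curvature blow up: $\|\nabla u(t)\|_{L^\infty}\asymp(T^*-t)^{-1}$ and $\p_{x_1}^2h(t,0)\sim C_2(T^*-t)^{-2}$.
\item The surface converges uniformly to a graph $h^*$, which is $C^1$ outside a discrete set, and
\[
h^*(x_1)-h^*(0)\asymp|x_1|^{\frac2{3-\nu}}\qquad\text{as }x_1\to0 .
\]
\end{enumerate}
\end{thm}

Here $\asymp$ means that the ratio stays between two positive constants.

\begin{rmk}
The condition $\nu\leq\nu_0$ says that $\lambda/\mu$ is large in terms of $\gamma$. It does not involve $\varepsilon$. Since $\delta$ is arbitrary, the flow can be as slow as we wish compared with the speed of sound. The data have large derivatives, so there is no conflict with \cite{MRS} or \cite{DM}.
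\end{rmk}

\begin{rmk}
Extended trivially in a second horizontal direction, these solutions solve the three-dimensional system of \cite{MRS} in a periodic layer, with zero friction on the bottom. That system therefore also has smooth solutions whose density blows up.
\end{rmk}

\subsection{Main difficulties, general strategies}
We start from a surface close to a cycloid, that is with $a_0\ll1$, and from a velocity for which $\dot a\simeq-1$. The viscous stress at the tip is then of size $1/a$. It compresses the fluid at the rate $\theta/a$, so that $\rho\simeq(a_0/a)^\theta$. The pressure is of size $a^{-\nu}$, which is smaller than the stress.

There are two obstacles. First, $\|\nabla u\|_{L^\infty}$ is not integrable in time, so high order norms must blow up. We show that their rate of blow-up does not depend on the number of conormal derivatives. By interpolation, a pointwise bound then implies the same bound for all conormal derivatives, with an arbitrarily small loss.

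Second, we must rule out self-contact. For the cycloid, the width of the gap at parameter $x$ is of order $x^3$. The pressure adds a term of order $x^{3-\nu}$, which dominates at small scales. With the wrong sign, the surface would touch itself before $a$ vanishes and the density would stay bounded. We reduce this sign to that of one number, and we determine it by a pointwise inequality along particle paths (Lemma \ref{sign}).

Several tools are borrowed. The conformal moments below are the conserved quantities of Stokes flow \cite{Hop,CHK}. The effective viscous flux and the energy estimate for $D_tu$ are due to Hoff \cite{Hoff}. We use conormal derivatives in the spirit of \cite{MR,MRS}. Letting top order norms blow up at a fixed rate is an idea from shock formation \cite{Chr}, and starting from an almost singular domain is the strategy of \cite{CCFGG,CS}.

\subsection{Sketch of the proof}
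The proof is a continuity argument, set up in Section 2. Sections 3 and 4 contain preliminaries.

\textbf{Step 1: energy estimates (Section 5).} In Lagrangian coordinates we prove that the solution is tempered and that the acceleration is almost bounded in the energy space.

\textbf{Step 2: the velocity near the tip (Section 6).} Through the conformal moments we show that the velocity is given by an explicit flow, up to errors whose gradient is integrable in time.

\textbf{Step 3: the density (Section 7).} We integrate along particle paths and obtain bounds with absolute constants.

\textbf{Step 4: the surface (Section 8).} We show that the pressure makes the coefficients $c_n$ negative, which keeps the surface a graph. Theorem \ref{main} is deduced in Section 9.

\section{Uniform a-priori estimates}

We first define the data. Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Unless stated otherwise, $\chi$ stands for $\chi(y)$. Let $\Phi(\xi)=ie^{i\xi}$ and
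\begin{equation}\label{data}
\begin{gathered}
\rho_0=1,\qquad w_0=\xi+\frac{ie^{i\xi}}{1+a_0},\\
u_0=\chi\Big\{\big(1-\tfrac k2\big)\Phi(\xi)+\tfrac k2\Phi(\bar\xi)-\tfrac k2\big(w_0(\xi)-w_0(\bar\xi)\big)\overline{\Phi'(\xi)/w_0'(\xi)}\Big\}.
\end{gathered}
\end{equation}
Then $|\nabla_\xi^ju_0|\lesssim R^{1-j}$ for $j\geq1$, and $u_0=\Phi$ on the surface. For $y\leq1$, the function $Q$ of Section 4 equals $-\Phi'/w_0'$. By \eqref{cplx} and \eqref{bc}, the stress condition holds, and $F|_{t=0}$ is supported in $1\leq y\leq2$ and bounded with all its derivatives. Also $\dot w=\Phi$ at $t=0$, so that $\dot a(0)=-(1+a_0)^2$.

To define the labels, let $\mathsf m(x,y)=\int_0^y|w_0'|^2dy'$, let $\mathsf m_w(x)$ be its value on the wall, and let $\bar{\mathsf m}$ be the mean of $\mathsf m_w$. At $t=0$ we set
\[
X_1=\int_0^x\frac{\mathsf m_w}{\bar{\mathsf m}}\,dx',\qquad X_2=\bar{\mathsf m}\,\frac{\mathsf m}{\mathsf m_w}.
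\]
Let $\cJ=\det\nabla_X\xi=1/(\rho|w'|^2)$. We have $\mathsf m_w=L+O(1)$ with bounded derivatives, and $y\p_y\log\mathsf m$ is bounded above and below. The implicit function theorem gives, at $t=0$, for $j\ge1$ and with constants independent of the parameters,
\begin{equation}\label{lab0}
\tfrac12\leq\p_1x\leq2,\qquad |\p_1^jx|\leq C_j,\qquad |\p_1^j\log y|+|\p_1^j\log\cJ|\leq C_j\,\omega^{1-j}/R .
\end{equation}

The compatibility condition of order $j\geq1$ on the surface prescribes $\p_2^{2j+1}u_0$, multiplied by an invertible matrix, in terms of normal derivatives of lower order. We satisfy all these conditions by adding to $u_0$ a symmetric Borel series $\sum_{j\geq1}\chi(X_2/\epsilon_j)X_2^{2j+1}\psi_j(X_1)$. We take the $\epsilon_j$ so small that the first $1/a_0$ derivatives in $X_1$ of this correction are smaller than $e^{-1/a_0}$ in $C^2$. The correction then affects none of the estimates below. Near the wall the data are at rest.

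Let $\epsilon_0$ be the absolute constant of Lemma \ref{geom}, and let $K$ be large in terms of $L$. We consider a smooth solution on $[0,T]$ with these data, and we assume
\begin{gather}
a>0,\qquad|\dot a+1|\leq\tfrac12,\qquad |c_n|\leq\epsilon_0n^{-11/4}\ \ (n\geq2),\qquad |\Im w|\leq2\ \text{ on }y=0,\tag{A1}\\
|\nabla u|\leq\min\big(K/a,\ a^{-1/20}/R\big),\qquad \tfrac14\leq\rho\leq KR^{-\theta},\tag{A2}\\
K^{-1}\leq|\p_1\xi|\leq K,\qquad |\nabla_\xi X_1|+\omega|\nabla_\xi\p_1\xi|\leq K,\qquad \omega\leq KR\leq K^2(\omega+y).\tag{A3}
\end{gather}
These inequalities are strict at $t=0$.

\begin{thm}\label{apriori}
There is an absolute constant $\nu_0>0$ such that, if $\nu\leq\nu_0$ and $a_0$ is small enough, then {\rm(A1)--(A3)} imply the same inequalities in strict form on $[0,T]$, together with
\begin{equation}\label{graph}
\Re w'(t,x)\geq\tfrac12a+\tfrac12(1-\cos x).
\end{equation}
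\end{thm}

This follows from Propositions \ref{tip}, \ref{flow} and \ref{shape}. Until the end of Section 8 we assume (A1)--(A3) and $\theta\le\nu\leq1/8$. In particular $a$ and $\omega$ decrease in time, and $dt\approx-da$.

\section{Preliminaries I: Useful lemmas}

\begin{lem}\label{geom}
If $\epsilon_0$ is a small absolute constant, then $\kappa=1+O(\epsilon_0)$ and, in the fluid,
\begin{equation}\label{taylor}
w'=\kappa(1+a-e^{i\xi})+O(|\xi|^{7/4}),\qquad w''=-i\kappa+O(|\xi|^{3/4}),\qquad |w'|\approx R .
\end{equation}
Moreover,
\begin{equation}\label{dj}
\frac1{w'}=\sum_{j\geq0}d_je^{ij\xi},\qquad |d_j-(1+a)^{-j-1}|\leq\tfrac1{10},
\end{equation}
and Korn's inequality $\|\nabla\phi\|_{L^2(\Omega_t)}\lesssim\|S\phi\|_{L^2(\Omega_t)}+\|\phi\|_{L^2(\Omega_t)}$ holds.
\end{lem}

\begin{proof}
Let $\zeta=e^{i\xi}$. Since $\kappa=-\sum nc_n$ and $\kappa a=\sum c_n$, we have $\kappa(1+a)=1+O(\epsilon_0)$ and
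\[
w'=\kappa(1+a-\zeta)+(1-\zeta)\sum_{n\geq2}c_n\sum_{j<n}(1-\zeta^j).
\]
This gives the expansions in \eqref{taylor}. In the algebra of power series with summable coefficients, the last sum has norm $O(\epsilon_0)$, and $(1-\zeta)/(1+a-\zeta)$ has norm at most $2$. Hence $w'/(1+a-\zeta)$ and its inverse are $1+O(\epsilon_0)$ in this algebra. We deduce $|w'|\approx R$ and \eqref{dj}.

For $0<x<\pi$ we get $-\frac\pi2-C\epsilon_0\leq\arg w'(x)\leq C\epsilon_0$. The curve made of the axis $\Re z=0$ above the tip and of this half of the surface is thus a uniformly Lipschitz graph in a frame turned by $\pi/4$. So each half-period of the fluid is a uniformly Lipschitz domain, and Korn's inequality holds on it with a uniform constant \cite{Ni}.
\end{proof}

By (A2) and Gronwall's lemma, $\nabla_X\eta$ and its inverse are bounded by a power of $1/a$. The H\"older norm in the definition of tempered functions may therefore be taken in any of our coordinates. A \emph{patch} is the part of the fluid in a disc of centre $\xi$ and radius $\min(R(\xi),1)/10$.

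\begin{lem}[Interpolation]\label{interp}
Let $f$ be tempered.
\begin{enumerate}
\item If $|f|\preceq\varpi$, where $|Z\varpi|\lesssim\varpi$ and $\varpi$ is bounded below by a power of $a$, then $f=\cO(\varpi)$.
\item Let $A=A(t)\geq1$. If for every $r<\infty$ the $L^r$ averages of $f/R^m$ on patches are $\preceq A$, then $f=\cO(AR^m)$.
\end{enumerate}
Both statements are local, and the first one also holds on the surface.
\end{lem}

\begin{proof}
On a segment of unit length of an orbit of $Z$, the weight $\varpi$ varies by a bounded factor, and
\[
\sup|Z^jf|\lesssim\sup|f|+(\sup|f|)^{1-j/l}(\sup|Z^lf|)^{j/l}.
\]
Taking $l$ large gives (1). Interpolation between $L^r$ and $C^{1/4}$ on a patch gives $|f|\preceq a^{-M'/r}AR^m$, with $M'$ independent of $r$. Since $|ZR|\lesssim\omega\lesssim R$, (2) follows from (1).
\end{proof}

Sums and products of tempered functions are tempered. By (1) and the Leibniz rule, so is $1/f$ when $f$ is tempered and $|f|\approx\varpi$.

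\begin{lem}[Oscillatory integrals]\label{osc}
Let $\mathbf z=Z\xi$. Assume that $\Lambda^{-1}\omega\le|\mathbf z|$, that $R\le\Lambda(\omega+y)$, and that $|Z^j\mathbf z|\leq\Lambda\omega$ and $|Z^j\div_\xi\mathbf z|\leq\Lambda$ for $j\leq10$. If $f$ is supported in $y\leq2$ and $n\geq1$, then
\begin{equation}\label{osc1}
\Big|\int e^{in\xi}f\,d\xi\Big|\leq C\Lambda^C\sum_{j\leq10}\int(1+nR)^{-10}|Z^jf|\,d\xi
\end{equation}
with $C$ absolute and $d\xi=dx\,dy$. In particular, if $-\frac18\leq m\leq3$ and either $|Z^jf|\leq R^m$ or $\|R^{-1-m}Z^jf\|_{L^2(d\xi)}\leq1$ for $j\le10$, the integral is at most $C\Lambda^Cn^{-2-m}(1+na)^{-2}$.
\end{lem}

\begin{proof}
The operator $(1+n^2|\mathbf z|^2)^{-1}(1-in\bar{\mathbf z}Z)$ leaves $e^{in\xi}$ unchanged, and $Z$ is tangent to the surface. Each integration by parts gains a factor $(1+n\omega)^{-1}$. Finally $e^{-ny}(1+n\omega)^{-10}\leq C\Lambda^{10}(1+nR)^{-10}$.
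\end{proof}

Below, $\p$ and $\bar\p$ are the usual complex derivatives.

\begin{lem}[Cauchy problem for $\bar\p$]\label{cauchy}
Let $-\frac18\leq m\leq1$, and let $U$ be tempered on the half-disc $\{|\xi|\leq1,\ y\geq0\}$. Assume that $|U|\preceq R^{1+m}$ on its boundary, and that $\|R^{-1-m}\bar\p U\|_{L^2(d\xi)}\preceq1$ or $\|R^{-1-m}\p U\|_{L^2(d\xi)}\preceq1$. Then $U=\cO(R^{1+m})$ for $|\xi|\leq\frac12$.
\end{lem}

\begin{proof}
Up to conjugation, we control $\bar\p U$. Fix a patch, on which $R\approx R_0$, and apply the Cauchy--Pompeiu formula to $U(\xi')(\xi'+iR_0)^{-3}$. We have $|\xi'+iR_0|\approx R(\xi')+R_0$. The points $\xi'$ at distance $\gtrsim R_0$ from the patch contribute
\[
\preceq 1+\int_{y=0}\frac{R^{1+m}}{(R+R_0)^4}\,dx+\Big(\int\frac{R^{2+2m}}{(R+R_0)^8}\,d\xi\Big)^{1/2}\lesssim R_0^{m-2}.
\]
The other points contribute $\preceq R_0^{m-2}$ in $L^r$ average. Indeed, on a bounded set the Cauchy integral of a bounded boundary function and the Cauchy transform of an $L^2$ function belong to every $L^r$. We conclude by Lemma \ref{interp}.
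\end{proof}

\section{Preliminaries II: Complex form of the equations}

We combine the effective viscous flux and the vorticity into
\[
Q=P-\theta^{-1}\div u-\tfrac i2\operatorname{curl}u .
\]
Since $2\p_zu=\div u+i\operatorname{curl}u$, we find
\begin{equation}\label{cplx}
\begin{gathered}
\div u=\theta(P-\Re Q),\qquad \p_zu=\tfrac\theta2(P-\Re Q)-i\Im Q,\\
F=-2\bar\p_zQ,\qquad \tr\Sigma=-(2-\theta)\Re Q-\theta P .
\end{gathered}
\end{equation}
Moreover $\Sigma\mathbf n=\frac12(\tr\Sigma)\mathbf n+(\bar\p_zu)\bar{\mathbf n}$ and $Q=-\frac12\tr\Sigma-\p_zu$. If $\tau$ is the unit tangent, it follows that
\begin{equation}\label{bc}
\Sigma\mathbf n=0\iff\p_\tau u=-Q\tau .
\end{equation}
We now pass to the variable $\xi$, to which $\p$ and $\bar\p$ refer from now on. Set
\[
q=w'Q,\qquad g=|w'|^2F,\qquad W=u-\dot w,\qquad b=W/w',\qquad E=q+\dot w' .
\]
Particles move in the $\xi$-plane with velocity $b$. On $y=0$, this velocity is a real odd function $\beta(x)$. From \eqref{cplx} and \eqref{bc},
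\begin{align}
&\bar\p q=\bar\p E=-\tfrac12g,\qquad \p W=w'\big(k\Re Q+\tfrac\theta2P\big)-E&&\text{in the fluid},\label{bulk}\\
&\p_xu=-q,\qquad W=w'\beta,\qquad E=-\p_x(w'\beta)&&\text{on }y=0 .\label{bdry}
\end{align}
For $n\geq1$ we define the moments
\[
\cM_n=\frac1{2\pi}\int_{y>0}e^{in\xi}|w'|^2d\xi=\frac12\sum_{l\geq0}c_l\,\frac{c_{n+l}}{n+l}.
\]
By \eqref{dj}, this triangular relation is inverted by
\begin{equation}\label{inv}
c_n=2n\sum_{j\geq0}d_j\cM_{n+j}.
\end{equation}

\begin{lem}\label{moments}
Let $\Gamma_n(\xi)=-i\int_0^\infty e^{-n\sigma}w'(\xi+i\sigma)\,d\sigma$, and let $\mathcal N$ be the supremum of $|\nabla u|+|P|+|\dot w'|$ over $\frac12\leq y\leq2$. Then
\begin{multline}\label{mom}
2\pi\dot\cM_n=\frac{2\theta}{2-\theta}\int\chi e^{in\xi}P|w'|^2d\xi+2\int\chi e^{in\xi}\Re(E\overline{w'})\,d\xi\\
-\frac2{2-\theta}\int\chi e^{in\xi}\Gamma_n\bar g\,d\xi+O(e^{-n/2}\mathcal N).
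\end{multline}
The Fourier coefficients of $\beta$ satisfy, for $n\ge1$,
\begin{equation}\label{beta}
|\beta_{\pm n}|\lesssim\sum_{l\geq n}\frac1l\Big(\Big|\int\chi e^{il\xi}g\,d\xi\Big|+e^{-l/2}\mathcal N\Big).
\end{equation}
\end{lem}

\begin{proof}
The function $G=e^{in\xi}\Gamma_n$ is periodic and holomorphic, with $\p_zG=e^{in\xi}$. For a holomorphic vector field, $\Sigma:\nabla G=\tr\Sigma\,\Re\p_zG$. Testing $F=\div\Sigma$ with $\chi G$ and $i\chi G$, we obtain from \eqref{cplx}
\[
\int\chi e^{in\xi}\big((2-\theta)\Re Q+\theta P\big)|w'|^2d\xi=\int\chi G\bar g\,d\xi+O(e^{-n/2}\mathcal N).
\]
Since $\p_t|w'|^2=2\Re(E\overline{w'})-2|w'|^2\Re Q$, this gives \eqref{mom}.

On $y=0$ we have $\beta=u/w'-\dot w/w'$, and the last term has no negative frequency. Hence $\beta_{-n}=\sum_jd_ju_{-n-j}$, where $u_l$ are the Fourier coefficients of $u|_{y=0}$. By \eqref{bdry}, $l|u_{-l}|=|q_{-l}|$. Integrating $\bar\p(\chi e^{il\xi}q)$ and using \eqref{bulk}, we get \eqref{beta}.
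\end{proof}

\section{High order energy estimates}

In this section $\|\cdot\|$ is the norm of $L^2(\Omega_t,dz)$. We set
\[
\cD=1+\sum_{j\leq10}\|\omega^j\nabla\p_1^j\dot v\| .
\]

\begin{prop}\label{energy}
The functions $v$, $\nabla_Xv$ and $\nabla_X\eta$ are tempered. Moreover,
\begin{equation}\label{acc}
\|v\|_{L^2(\cS)}+\|\dot v\|_{L^2(\cS)}\lesssim1,\qquad \sum_{j\leq10}\|Z^j\dot v\|_{L^2(\cS)}\preceq1,\qquad\int_0^t\cD^2dt'\preceq1 .
\end{equation}
\end{prop}

\begin{proof}
For every $\phi$ that vanishes on the wall (no-slip case) or is tangent to it (slip case),
\begin{equation}\label{weak}
\sr\int_\cS\dot v\cdot\phi\,dX+\int_\cS J\,\Sigma:\big(\nabla_X\phi\,(\nabla_X\eta)^{-1}\big)dX=0 .
\end{equation}
Let $G_j=\nabla\p_1^j\eta$ for $j\ge1$ and $H_j=\nabla\p_1^jv$ for $j\ge0$. Then
\[
\p_1G_j=G_{j+1}-G_jG_1,\quad\p_1H_j=H_{j+1}-H_jG_1,\quad\p_1J=J\tr G_1,\quad\p_tG_j=H_j-G_jH_0 .
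\]
Since $\p_1\eta=w'\p_1\xi$, the matrices $\mathsf g=\omega G_1$ and $\mathsf h=aH_0$ are bounded by (A2), (A3) and \eqref{taylor}. So are $a\rho^\gamma$ and $|\p_1\eta||\nabla\omega|$.

\underline{Step 1: a rate of blow-up independent of the order.} In this step $C$ does not depend on $j$. Applying $\p_1^j$ to the equation, we get
\begin{equation}\label{weakj}
\sr\int_\cS\p_1^j\dot v\cdot\phi\,dX+\int_{\Omega_t}(\mathbb LH_j+\cR_j):\nabla\phi\,dz=0,
\end{equation}
where $\mathbb LH=\frac12(H+H^t)+(\theta^{-1}-1)\tr H\,\mathrm{Id}$. The remainder $\cR_j$ is a sum of products
\[
H_{j_0}G_{j_1}\cdots G_{j_l},\qquad \rho^\gamma G_{j_1}\cdots G_{j_l},\qquad G_{j_1}\cdots G_{j_l},
\]
with $l\geq1$ and total index $j$. The terms containing $G_j$ come from the linearization of \eqref{weak}, so their coefficients do not depend on $j$. Put
\[
N_j=1+a\|H_0\|+\sum_{1\le i\leq j}\big(\|\omega^iG_i\|+a\|\omega^iH_i\|\big).
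\]
We claim that
\begin{equation}\label{tame}
a\|\omega^j\cR_j\|\leq C\|\omega^jG_j\|+C_jN_{j-1}.
\end{equation}
Indeed, $\omega^iG_i-Z^{i-1}\mathsf g$ is a sum of products of derivatives of $\mathsf g$ of total order at most $i-2$, with bounded coefficients. Likewise $a\omega^iH_i-Z^i\mathsf h$ has total order at most $i-1$ in $(\mathsf g,\mathsf h)$. We use the Gagliardo--Nirenberg inequalities on the orbits of $Z$, along which the density $J\omega$ of the measure varies slowly. By induction, they bound by $C_jN_{j-1}$ all products of total order at most $j-2$, and also $Z^{j-1}\mathsf h$. Besides the terms containing $G_j$, there remain the products $Z^i\mathsf h\,Z^{j-1-i}\mathsf g$ with $i\geq1$. They are bounded by
\[
C_jN_{j-1}^{\frac i{j-1}}\big(\|\omega^jG_j\|+N_{j-1}\big)^{1-\frac i{j-1}},
\]
and Young's inequality gives \eqref{tame}.

We take $\phi=\omega^{2j}\p_1^jv$ in \eqref{weakj}. Since $\p_1^jv=H_{j-1}\p_1\eta$, the terms in which $\nabla$ falls on $\omega$ are controlled by $\|\omega^{j-1}H_{j-1}\|$. So is the lower order term in Korn's inequality for $\omega^j\p_1^jv$. Let $e_j=\sr\|\omega^j\p_1^jv\|^2_{L^2(\cS)}$. As $\omega$ decreases in time,
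\[
\dot e_j+\frac1C\|\omega^jH_j\|^2\leq\frac C{a^2}\|\omega^jG_j\|^2+\frac{C_j}{a^2}N_{j-1}^2,\qquad
\frac d{dt}\|\omega^jG_j\|\leq\|\omega^jH_j\|+\frac Ca\|\omega^jG_j\| .
\]
Recall that $\dot a\leq-\frac12$. For $M$ large, independently of $j$, we deduce
\[
\frac d{dt}\Big(a^{2M}e_j+a^{2M-1}\|\omega^jG_j\|^2\Big)+\frac{a^{2M}}{2C}\|\omega^jH_j\|^2+a^{2M-2}\|\omega^jG_j\|^2\leq C_ja^{2M-2}N_{j-1}^2 .
\]
Since $N_0\leq C$, induction on $j$ gives
\begin{equation}\label{toporder}
a^{2M}e_j+a^{2M-1}\|\omega^jG_j\|^2+\int_0^ta^{2M-2}N_j^2\,dt'\leq C_j .
\end{equation}

\underline{Step 2: the acceleration.} Differentiating \eqref{weak} in time, we get
\begin{equation}\label{weakt}
\sr\int_\cS\ddot v\cdot\phi\,dX+\int_{\Omega_t}(\mathbb L\nabla\dot v+\cR'):\nabla\phi\,dz=0,\qquad|\cR'|\lesssim|\nabla u|^2+\rho^\gamma|\nabla u| .
\end{equation}
By (A2), $\|\cR'\|^2\lesssim a^{-1/5}\int R^{-2}d\xi\preceq a^{-1/5}$, which is integrable in time. Taking $\phi=\dot v$, we find
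\[
\|\dot v\|_{L^2(\cS)}^2+\int_0^t\|\nabla\dot v\|^2dt'\lesssim1,
\]
and hence $\|v\|_{L^2(\cS)}\lesssim1$.

\underline{Step 3: normal derivatives.} Here ``bounded'' means bounded by a fixed power of $1/a$. From
\[
\frac d{dt}\|\nabla_X\p_1v\|_{L^2(\cS)}^2=-2\int_\cS\nabla_X\p_1^2v:\nabla_X\dot v\,dX
\]
and the first two steps, $\p_1\nabla u$ is bounded in $L^2$. Thus $\p_1Q$ is bounded in $L^2$, and so is $\bar\p_zQ=-F/2$. Since $|\p_1\eta|\gtrsim a$, these two derivatives control $\nabla Q$. The equation $D_t\log\rho=\theta(\Re Q-P)$ and Gronwall's lemma then bound $\nabla\rho$ in $L^2$. By \eqref{cplx}, $\p_zu$ is bounded in $H^1$. The identity $\p_1v=\p_1\eta\,\p_zu+\overline{\p_1\eta}\,\bar\p_zu$ gives the same for $\bar\p_zu$. Finally $\p_t\nabla_X\eta=\nabla u\,\nabla_X\eta$ shows that $\eta$ and $v$ are bounded in $H^2(\cS)$.

We now use the coordinate $\int dX_1/\omega$, in which $Z$ has constant coefficients. We interpolate the $H^2$ bound with the $L^2$ bounds \eqref{toporder} for $Z^l\eta$ and $Z^lv$, with $l$ large. For every $j$, this bounds $Z^j\eta$ and $Z^jv$ in $H^{15/8}$, with an exponent independent of $j$. Since $H^{7/8}\subset C^{1/4}$ in the normal variable, the first assertion of the proposition follows.

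\underline{Step 4: conormal derivatives of the acceleration.} Lemma \ref{interp} now gives
\begin{equation}\label{coef}
\mathsf g=\cO(1),\qquad\p_1\eta=\cO(R),\qquad\rho=\cO(\rho),\qquad\nabla u=\cO(a^{-1/20}/R).
\end{equation}
We apply $\p_1^j$ to \eqref{weakt} and test with $\omega^{2j}\p_1^j\dot v$. By \eqref{coef}, the remainder multiplied by $\omega^j$ has norm $\preceq a^{-1/10}+\sum_{i<j}\|\omega^i\nabla\p_1^i\dot v\|$. As in Step 1, it follows that
\[
\|\omega^j\p_1^j\dot v(t)\|^2_{L^2(\cS)}+\int_0^t\|\omega^j\nabla\p_1^j\dot v\|^2dt'\preceq1+\sum_{i<j}\int_0^t\|\omega^i\nabla\p_1^i\dot v\|^2dt' .
\]
Induction on $j$ ends the proof.
\end{proof}

We record two consequences. First, $\|\dot v\|_{H^1(d\xi)}\lesssim\cD$ by Poincar\'e's inequality, and $\|\dot v\|_{C^{1/4}}\le a^{-C}\cD$ because $\cD$ controls $\dot v$ and $\p_1\dot v$ in $H^1$. Interpolating as in Lemma \ref{interp}, we get $\|\dot v\|_{L^\infty}\preceq\cD$. Second, by \eqref{acc},
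\begin{equation}\label{dyadic}
\int_{\{\alpha/2\leq a\leq\alpha\}}\cD\,dt\leq C_\delta\,\alpha^{1/2-\delta}\qquad(0<\alpha\le a_0).
\end{equation}
Therefore $|v-v|_{t=0}|\lesssim a_0^{1/3}$. So $|u|$ is bounded by an absolute constant, and the last inequality of (A1) is strict.

\begin{lem}\label{conf}
We have $|w^{(j+1)}|\preceq R^{1-j}$ for every $j\ge0$. The functions $\xi$, $w'$, $\beta$, $\dot w$, $\dot w'$ are tempered, and
\[
\p_1\xi=\cO(1),\qquad\nabla_\xi\p_1\xi=\cO(1/\omega).
\]
\end{lem}

\begin{proof}
On $y=0$ we have $\omega\approx R$, $\Im\log w'=\arg\p_1\eta$ and $dX_1/dx=|w'|/|\p_1\eta|$. Rescale a boundary patch to unit size. The holomorphic function $\log w'$ has bounded oscillation in $C^{1/2}$ there, by \eqref{taylor}. If it is $C^{j,1/2}$, then $X_1(x)$ is $C^{j+1,1/2}$, and so is $\Im\log w'$ on the boundary, by \eqref{coef}. Schauder's estimate then shows that $\log w'$ is $C^{j+1,1/2}$ on a smaller patch. The bounds are polynomial in the constants of \eqref{coef}. Together with Cauchy's estimates in the interior, this proves the first claim. The statements on $\xi$ and $w'$ follow from $\p_1\xi=\p_1\eta/w'$, the chain rule and Lemma \ref{interp}.

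The function $\beta$ is real, has mean zero, and has the same negative frequencies as $u/w'$. The Hilbert transform preserves the family of bounds $|(R\p_x)^jf|\leq C_ja^{-M}$, up to a change of $M$, as one sees by splitting its kernel at distance $R/10$. So $\beta$ is tempered. The holomorphic function $\dot w$ has boundary values $u-w'\beta$, hence $|\dot w^{(j)}|\leq C_ja^{-M}R^{-j}$.
\end{proof}

Consequently $Q$, $q$, $W$, $E$, $b$, $\nabla_\xi W$ and $\nabla_\xi b$ are tempered. Since $\div_\xi\mathbf z=\p_1\omega+Z\log\cJ$, Lemma \ref{osc} applies with $\Lambda\preceq1$.

\section{Control of the velocity near the tip}

Define $B$, $\tilde b$ and $\tilde Q$ by
\begin{equation}\label{model}
B=k|\dot a|\,\frac{y+2a}{R^2},\qquad b=iyB+\tilde b,\qquad \Re Q-P=|\dot a|\,\frac{y+a}{R^2}+\tilde Q .
\end{equation}

\begin{prop}\label{tip}
With $C$ absolute, we have
\begin{gather}
\nabla_\xi\tilde b=\cO(R^{-1/4}),\qquad\tilde Q=\cO(R^{-1/4}),\qquad|\nabla u|\leq C/R+C_\delta a^{-\delta}R^{-1/4},\label{err}\\
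|\dot a+1|+|\kappa-1|\lesssim a_0^{1/6}.\label{speed}
\end{gather}
If $a\to0$, then $\dot a$ and $\kappa$ have limits. For $n\geq2$,
\begin{equation}\label{Mn}
\Big|\cM_n(t)-\frac\theta{\pi(2-\theta)}\int_0^t\kappa^2\int\chi e^{in\xi}\rho^\gamma R^2\,d\xi\,dt'\Big|\leq a_0^{1/9}n^{-41/8}.
\end{equation}
\end{prop}

\begin{proof}
\underline{Step 1: away from the tip.} Taking $\phi=v$ in \eqref{weak} and using \eqref{acc}, we get $\|\nabla u\|_{L^2}\lesssim1$. In the region $R\geq\frac1{100}$ the boundary is uniformly $C^2$, $P$ is bounded and $F$ is bounded in $L^2$. The local $W^{1,r}$ estimates for the Lam\'e system \cite{ADN} and Lemma \ref{interp} give $\nabla u=\cO(1)$ for $R\geq\frac1{10}$.

Since $g=\sr\rho|w'|^2\dot v$ and $dX=\rho|w'|^2d\xi$, Proposition \ref{energy} and Poincar\'e's inequality yield
\begin{equation}\label{gm}
\sum_{j\leq10}\|R^{-1-m}Z^jg\|_{L^2(d\xi)}\preceq D_m\quad\text{for }m\in\{-\tfrac18,\tfrac34\},\qquad D_{-1/8}=1,\quad D_{3/4}=\cD .
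\end{equation}
Formula \eqref{beta} only uses the bound on $\nabla u$ and $P$ in $\mathcal N$. With Lemma \ref{osc} it gives
\begin{equation}\label{betan}
|\beta_{\pm n}|\preceq D_mn^{-2-m}.
\end{equation}
In particular $|\dot w|\preceq1$ on $y=0$, and then everywhere. By Lemma \ref{interp} on the boundary, and since $\dot w$ is holomorphic, $|\dot w'|\preceq1/R$. Thus $\mathcal N\preceq1$, and all the estimates below hold for $R\geq\frac1{10}$.

\underline{Step 2: the inertial terms.} Since $\beta$ is odd, \eqref{betan} and Lemma \ref{interp} give
\[
\beta=\cO(R^{7/8}),\qquad|\beta'(0)|\preceq\cD,\qquad\beta=\beta'(0)x+\cO(\cD R^{7/4}).
\]
Let $E_1=-\kappa\beta'(0)\big(a+2(1-e^{i\xi})\big)$, which is holomorphic. By \eqref{bdry} and \eqref{taylor}, we have on $y=0$
\begin{equation}\label{Eest}
E=\cO(R^{7/8}),\qquad E-E_1=\cO(\cD R^{7/4}).
\end{equation}
By \eqref{bulk}, \eqref{gm} and Lemma \ref{cauchy}, these bounds hold in the whole fluid.

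We now estimate \eqref{mom} for $n\geq2$. We have $\Re(E\overline{w'})=\cO(R^{15/8})$. We also have
\[
\Re(E\overline{w'})=\kappa\Re\big(E_1\overline{(1+a-e^{i\xi})}\big)+\cO(\cD R^{11/4}).
\]
The first term on the right is a trigonometric polynomial of degree one in $x$, so it does not contribute. Next, $\Gamma_n=\cO(n^{-2}+n^{-1}R)$ by Lemma \ref{conf}. Lemma \ref{osc} therefore gives, for both values of $m$,
\begin{equation}\label{mom2}
\Big|2\pi\dot\cM_n-\frac{2\theta}{2-\theta}\int\chi e^{in\xi}P|w'|^2d\xi\Big|\preceq D_m\,n^{-4-m}(1+na)^{-2}.
\end{equation}

\underline{Step 3: the stress.} Since $P|w'|^2=\cO(R^{15/8})$, \eqref{mom2} with $m=-\frac18$ shows that $|\dot\cM_n|\preceq n^{-31/8}$ for $n\geq2$. Differentiating the definition of $\cM_n$ and inverting as in \eqref{inv}, we get
\[
\frac{\dot c_n}n=\sum_{j\geq0}d_j\Big(2\dot\cM_{n+j}-\sum_{l\geq1}\dot c_l\,\frac{c_{n+j+l}}{n+j+l}\Big).
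\]
By (A1), for $n\ge2$,
\[
|\dot c_n|\leq C_\delta a^{-\delta}n^{-15/8}+C\epsilon_0n^{-7/4}\sum_l|\dot c_l| ,
\]
with $C$ absolute. Also $|\dot c_1|\preceq1$ by Step 1. As $\epsilon_0$ is small, summation gives $\sum|\dot c_l|\preceq1$, and then $|\dot c_n|\preceq n^{-7/4}$. Hence $\dot w'-\dot w'(0)=\cO(R^{3/4})$ and $|\dot\kappa|=|\dot w''(0)|\preceq a^{-1/4}$. Since $\dot w'(0)=\kappa\dot a+a\dot\kappa$, we obtain from \eqref{Eest}
\begin{equation}\label{qest}
\dot w'=\kappa\dot a+\cO(R^{3/4}),\qquad q=\kappa|\dot a|+\cO(R^{3/4}),\qquad Q=\frac{|\dot a|}{a-i\xi}+\cO(R^{-1/4}).
\end{equation}
This proves the bound on $\tilde Q$.

\underline{Step 4: the velocity.} For $|\xi|\le1$, let
\[
W_0=i\kappa k|\dot a|\,\frac{y(y+2a)}{a+i\bar\xi},\qquad\text{so that}\qquad\p W_0=\kappa(a-i\xi)\,k\Re\frac{|\dot a|}{a-i\xi}.
\]
By \eqref{bulk}, \eqref{Eest} and \eqref{qest}, $U=W-W_0$ satisfies $\p U=\cO(R^{3/4})$. On $y=0$ we have $U=w'\beta=\cO(R^{15/8})$. Lemma \ref{cauchy} gives $U=\cO(R^{7/4})$. On each patch we apply the $W^{1,r}$ estimate for the Dirichlet problem $\Delta U=4\bar\p(\p U)$, and then Lemma \ref{interp}. This gives $\nabla_\xi U=\cO(R^{3/4})$. Dividing by $w'$ and using \eqref{taylor}, we obtain the bound on $\nabla_\xi\tilde b$. The bound on $\nabla u$ follows from $u=U+W_0+\dot w$ and \eqref{qest}.

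\underline{Step 5: the closing speed.} Let $q_0(t)=q(t,0)$, so that $q_0(0)=1$. By \eqref{bdry} and \eqref{qest},
\[
|u(t,x)-u(t,0)+q_0(t)x|\preceq x^{7/4}\qquad\text{on }y=0,\ x\geq a .
\]
Let $t'<t$ with $a(t)\geq a(t')/2$. The tip is a particle, by symmetry. Consider the surface particle located at $x=a(t')^{1/4}$ at time $t'$. By \eqref{err}, its coordinate $x$ changes by a relative amount $\preceq a^{3/4}$ between $t'$ and $t$. By \eqref{dyadic}, the velocities of both particles change by $\preceq a^{1/2}$. Therefore
\[
|q_0(t)-q_0(t')|\preceq a^{1/4}+a^{3/16}.
\]
We sum over dyadic intervals and use \eqref{qest} together with $|\dot\kappa|\preceq a^{-1/4}$. This gives \eqref{speed} and the existence of the limits.

\underline{Step 6: the moments.} By \eqref{taylor}, $P|w'|^2=\kappa^2PR^2+\cO(R^{21/8})$. Moreover $\int\chi e^{in\xi}R^2d\xi=0$ and $\cM_n(0)=0$ for $n\geq2$. We integrate \eqref{mom2} in time with $m=\frac34$, using \eqref{dyadic} and Lemma \ref{osc}. The left side of \eqref{Mn} is then at most
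\[
C_\delta\,n^{-19/4}\min(a_0,1/n)^{1/2-\delta}+C_\delta\,n^{-37/8}\min(a_0,1/n)^{1-\delta}.
\]
This proves \eqref{Mn}.
\end{proof}

By \eqref{err} and \eqref{speed}, the bounds on $\nabla u$ in (A2) and on $\dot a$ in (A1) are strict.

\section{Control of the density}

In this section and the next one, $C$ denotes absolute constants. Let $\ell=\theta^{-1}\log\rho$, so that $\rho^\gamma=e^{\nu\ell}$, and let $\epsilon=a^{-1/3}$. For $a_0$ small, \eqref{err} and Lemma \ref{conf} give
\begin{equation}\label{eps}
|\nabla_\xi\p_1^j\tilde b|+|\p_1^j\nabla_\xi\tilde b|+|\p_1^j\tilde Q|\leq\epsilon\,\omega^{-j}\quad(j\leq12),\qquad\int_0^T\epsilon\,dt\leq Ca_0^{2/3}.
\end{equation}
Constants that depend on the parameters are harmless when they multiply $\epsilon$, and we omit them. Along a particle path,
\begin{equation}\label{ode}
\dot x=\tilde b_1,\qquad\dot y=yB+\tilde b_2,\qquad\p_t\ell=|\dot a|\frac{y+a}{R^2}+\tilde Q,\qquad\p_t\log\cJ=\p_y(yB)+\div_\xi\tilde b .
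\end{equation}

\begin{prop}\label{flow}
For $1\leq j\leq11$,
\begin{gather}
\tfrac13\leq\p_1x\leq3,\quad|\p_1^jx|\leq C\omega^{1-j},\quad|\p_1^j\log y|\leq C\omega^{1-j}/R,\quad|\p_1^j\ell|+|\p_1^j\log\cJ|\leq C\omega^{-j},\label{f1}\\
|\nabla_\xi X_1|+\omega|\nabla_\xi\p_1\xi|\leq C,\label{f2}\\
\ell\geq-\tfrac12,\qquad\Big|\ell-\log_+\frac{a_0}R\Big|\leq C,\qquad\Big|\ell-\log\frac{a_0}a\Big|\leq C\,\frac{|x|+y}a+Ca_0^{2/3}.\label{f3}
\end{gather}
In particular {\rm(A2)} and {\rm(A3)} are strict, and Lemma \ref{osc} holds with an absolute constant $\Lambda$.
\end{prop}

\begin{proof}
We have $\tilde b_1=0$ on $x=0$ by symmetry, and $\tilde b_2=0$ on $y=0$. Hence $|\tilde b_1|\leq\epsilon|x|$ and $|\tilde b_2|\leq\epsilon y$. Also $0\leq yB\leq|\dot a|$. So, up to bounded factors, $|x|$ is constant along a path, $y$ increases and $y+a$ decreases. For $t'\leq t$ this gives
\[
(|x|+y)(t')\leq C(|x|+y)(t),\qquad R(t')\geq C^{-1}\big(R(t)+a(t')\big),
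\]
and therefore
\begin{equation}\label{path}
\int_0^t\frac{dt'}{R^2}\leq\frac C{R(t)},\qquad\int_0^t\frac{|x|+y}{R^2}\,dt'\leq C .
\end{equation}

\underline{Proof of \eqref{f3}.} The first bound is clear from \eqref{ode} and \eqref{eps}. The third follows from $|(y+a)R^{-2}-a^{-1}|\leq C(|x|+y)a^{-2}$. For the second, we apply the third bound at the time when $a(t')=\min(a_0,R(t))$. After that time $\ell$ changes by at most $C$.

\underline{Proof of \eqref{f1}.} Since $|\p_1^j\tilde b|\leq\epsilon\omega^{1-j}$ and $\omega$ decreases, the bounds on $x$ follow from \eqref{lab0}. Let $\sigma=\log y$, so that $\p_t\sigma=B+\tilde b_2/y$. We have $|\p_x^i\p_\sigma^lB|\leq CR^{-1-i}$, with an extra factor $y/R$ if $l\geq1$. The function $\p_1^i\tilde b_2$ vanishes on $y=0$, so for $i\ge1$
\[
|\p_1^i\tilde b_2|/y\leq\epsilon\,\omega^{1-i}\min(y^{-1},\omega^{-1})\leq C\epsilon\,\omega^{1-i}/R .
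\]
Assume the bound on $\p_1^i\sigma$ for $i<j$. The chain rule gives
\[
|\p_t\p_1^j\sigma|\leq C\Big(\frac y{R^2}+\epsilon\Big)|\p_1^j\sigma|+C\Big(\frac1{R^2}+\frac\epsilon R\Big)\omega^{1-j}.
\]
We conclude by Gronwall's lemma, \eqref{lab0} and \eqref{path}. In the same way, $\p_t\p_1^j\ell$ and $\p_t\p_1^j\log\cJ$ are bounded by $CR^{-2}\omega^{1-j}+\epsilon\omega^{-j}$, and we integrate using \eqref{path}.

\underline{Proof of \eqref{f2}.} The vectors $\pi=\nabla_\xi X_1$ and $\pi=\nabla_\xi\p_1x$ are bounded at $t=0$. They solve $D_t\pi=-(\nabla_\xi b)^t\pi+f$, with $f=0$ and $f=\nabla_\xi\p_1\tilde b_1$ respectively. The only entry of $\nabla_\xi b$ that is not bounded by $CyR^{-2}+\epsilon$ is $\p_yb_2=B+O(yR^{-2}+\epsilon)$, and $B\geq0$. Hence
\[
D_t|\pi|\leq C(yR^{-2}+\epsilon)|\pi|+|f| .
\]
By \eqref{path}, $|\nabla_\xi X_1|\leq C$ and $|\nabla_\xi\p_1x|\leq C/\omega$. The two derivatives of $\p_1y$ are then recovered from
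\[
\div_\xi\p_1\xi=\p_1\log\cJ,\qquad\p_1x\,\p_x(\p_1y)+\p_1y\,\p_y(\p_1y)=\p_1^2y .\qedhere
\]
\end{proof}

\section{Regularity of the surface}

\subsection{The limiting profile}
We describe the solution of \eqref{ode} when $\theta=0$, the error terms vanish and $a_0=\infty$. In this subsection $x\in\mathbb R$, $s=x^2$ and $R^2=s+(y+a)^2$. Given $y\geq0$ and $\alpha\geq a>0$, define $Y(\alpha)\geq\alpha$ by
\begin{equation}\label{cubic}
s(Y-\alpha)+\tfrac13(Y^3-\alpha^3)=sy+\tfrac13\big((y+a)^3-a^3\big).
\end{equation}
Then $y(\alpha)=Y-\alpha$ solves $dy/d\alpha=-y(y+2\alpha)/(s+Y^2)$. It is the past trajectory of the particle. We set
\[
\ell_*(x,y,a)=\lim_{A\to\infty}\Big(\int_a^A\frac Y{s+Y^2}\,d\alpha-\log A\Big).
\]
Thus $\ell_*(\tau x,\tau y,\tau a)=\ell_*(x,y,a)-\log\tau$ for $\tau>0$, and
\begin{equation}\label{transport}
-\p_a(R^2\ell_*)+\p_y\big(y(y+2a)\ell_*\big)=y+a .
\end{equation}

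\begin{lem}[The sign]\label{sign}
We have $|\p_s^j\ell_*|\leq C_jR^{-2j}$ for $j\geq1$, and $\p_s^3\ell_*<0$. The number
\[
I_*=-\int_0^\infty\Big(\int_{y>0}e^{i\xi}R^2\ell_*\,d\xi\Big)da,
\]
where the inner integral is defined by integration by parts in $x$, is finite and positive.
\end{lem}

The proof is in the Appendix.

\subsection{The surface remains a graph}

\begin{prop}\label{shape}
There are absolute constants $\nu_0$ and $\Lambda_0$ such that, if $\nu\leq\nu_0$ and $a_0$ is small, then
\begin{align}
|\cM_n|&\leq C\theta\nu\,n^{-5}\min\big(na_0,(na_0)^\nu\big)+a_0^{1/9}n^{-41/8}&&(n\geq2),\label{up}\\
c_n&\leq-C^{-1}\theta\nu\,(na_0)^\nu n^{-3}&&(\Lambda_0/a_0\leq n\leq a^{-2/3}).\label{neg}
\end{align}
Moreover $|c_n|\leq Ca_0^{1/9}n^{-11/4}$ for $n\geq2$, and \eqref{graph} holds.
\end{prop}

\begin{proof}
Let $\ell_n=\log_+(na_0)$ and $f_n=\nu^{-1}(e^{\nu(\ell-\ell_n)}-1)R^2$. As $\int\chi e^{in\xi}R^2d\xi=0$, the main term in \eqref{Mn} equals
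\begin{equation}\label{mainterm}
\frac{\theta\nu\,e^{\nu\ell_n}}{\pi(2-\theta)}\int_0^t\kappa^2\int\chi e^{in\xi}f_n\,d\xi\,dt' .
\end{equation}
By Proposition \ref{flow}, $|\ell-\ell_n|\leq C+|\log nR|$ and
\begin{equation}\label{fn}
|Z^jf_n|\leq CR^2\big((nR)^{1/2}+(nR)^{-1/2}\big)\qquad(j\leq10).
\end{equation}
Lemma \ref{osc} bounds the inner integral in \eqref{mainterm} by $Cn^{-4}(1+na)^{-2}$. This proves \eqref{up}. In particular $|\cM_n|\leq Ca_0^{1/9}n^{-19/4}$, and \eqref{inv} gives the bound on $|c_n|$.

We next claim that, if $\nu_0$ is small and $\Lambda_0$ is large, then
\begin{equation}\label{claim}
\Big|n^5\int_0^t\kappa^2\int\chi e^{in\xi}f_n\,d\xi\,dt'+I_*\Big|\leq\frac{I_*}2\qquad\text{for }\frac{\Lambda_0}{a_0}\leq n\leq\frac1{\Lambda_0a(t)}.
\end{equation}
We insert the cut-off $\chi(nR/\Lambda_1)$ in this integral, and $\chi(R/\Lambda_1)$ in the integral defining $I_*$. By \eqref{osc1}, \eqref{fn} and Lemma \ref{sign}, this changes each of them by at most $C/\Lambda_1$. We fix $\Lambda_1$ large. By \eqref{fn}, the times at which $na\leq1/\Lambda_2$ contribute at most $C(\Lambda_1)/\Lambda_2$, and we fix $\Lambda_2$ large. In view of \eqref{speed}, it remains to show that
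\[
\ell(t',\xi)-\ell_n-\ell_*(nx,ny,na)
\]
is uniformly small on the set $\{na\geq1/\Lambda_2,\ nR\leq2\Lambda_1\}$.

We follow the particle backwards until $a=\Lambda_3/n$, where $\Lambda_1\ll\Lambda_3\leq\Lambda_0$. At that time $\ell-\ell_n=-\log\Lambda_3+O(\Lambda_1/\Lambda_3)+O(a_0^{2/3})$ by \eqref{f3}. On the limiting trajectory, likewise, $\ell_*=-\log\Lambda_3+O(\Lambda_1/\Lambda_3)$. We fix $\Lambda_3$ large. In between, we use $(nx,ny)$ as unknowns and $na$ as time, which ranges over a fixed compact subset of $(0,\infty)$. By \eqref{eps}, the system \eqref{ode} is then a perturbation of the system defining $\ell_*$, and the perturbation tends to zero in $L^1$ in time as $\theta\to0$ and $a_0\to0$. Continuous dependence for differential equations proves \eqref{claim}.

By \eqref{Mn}, \eqref{mainterm} and \eqref{claim}, we have $\cM_n\leq-C^{-1}\theta\nu(na_0)^\nu n^{-5}$ in the range of \eqref{claim}, once $a_0$ is small. We insert this in \eqref{inv}. By \eqref{dj}, $d_j\geq\frac12$ for $j\leq1/(\Lambda_0a)$. By \eqref{up}, the moments of index larger than $1/(\Lambda_0a)$ are negligible when $n\leq a^{-2/3}$. This gives \eqref{neg}.

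Finally we write
\[
\Re w'(x)=\kappa a+\sum_{n\geq1}(-c_n)(1-\cos nx).
\]
We have $-c_1\geq\frac34$. The terms in the range of \eqref{neg} are nonnegative. The terms with $n>a^{-2/3}$ add up to at most $Ca^{7/6}$ in modulus, by (A1). For the other terms we use $1-\cos nx\leq n^2(1-\cos x)$ and, by \eqref{inv} and \eqref{up},
\[
\sum_{2\leq n\leq\Lambda_0/a_0}n^2|c_n|\leq C\sum_{l\geq2}\min(l,\Lambda_0/a_0)^4|\cM_l|\leq C\theta\nu\Lambda_0+Ca_0^{1/9}.
\]
This is at most $\frac14$ after decreasing $\nu_0$. We obtain \eqref{graph}.
\end{proof}

This completes the proof of Theorem \ref{apriori}.

\section{Proof of Theorem \ref{main}}

In the labels $X$, \eqref{weak} is a strongly parabolic system for $v$, with coefficients depending on $\nabla_X\eta$. We use the classical local theory in the following form. Existence and uniqueness go back to \cite{Ta,SV}, see also \cite{EBS}. The continuation criterion follows from the Schauder estimates of \cite{So}, which bound the higher norms of $v$ linearly in terms of those of $\eta$, and from Gronwall's lemma.

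\begin{thm}\label{local}
For smooth periodic data with $\rho_0>0$ that satisfy the compatibility conditions of all orders, there is a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, one of the following is unbounded on $[0,T^*)$: the slope of the surface, the inverse of its distance to the wall, $\|\rho\|_{L^\infty}$, or $\|(\nabla_X\eta,\nabla_Xv)\|_{C^{1/4}}$.
\end{thm}

We apply this to the data of Section 2. By uniqueness the solution is symmetric. By Theorem \ref{apriori} and continuity, (A1)--(A3) hold on $[0,T^*)$. Since $\dot a\leq-\frac12$, we have $T^*\leq2a_0$. If $a$ stayed away from $0$, then \eqref{graph}, (A1), (A2) and Proposition \ref{energy} would contradict Theorem \ref{local}. Hence $a\to0$, and Proposition \ref{tip} gives
\[
a(t)\sim\sigma_*(T^*-t),\qquad\kappa\to\kappa_*,\qquad\text{with }\sigma_*,\kappa_*>0 .
\]

At the tip, \eqref{ode} gives $\ell=\log(a_0/a)+\int_0^t\tilde Q\,dt'$, and the integral converges. Together with \eqref{f3}, this proves (1) and $\rho\geq\frac12$. The curvature at the tip has modulus $1/(\kappa a^2)$, and $|Q(t,0)|\approx1/a$ by \eqref{qest}. With (A2), this proves (2).

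Since $|\dot w|\preceq1$ and (A1) holds, $w(t)$ converges in $C^2$ on $y=0$ to a limit $w_*$. By \eqref{graph}, $\Re w_*'\geq\frac12(1-\cos x)$. So the limit curve is a graph, which is $C^1$ away from the tips, and the graphs converge uniformly. By \eqref{inv}, \eqref{up} and \eqref{neg}, the coefficients of $w_*'$ satisfy $-c_n\asymp n^{-3+\nu}$ for large $n$. Therefore, as $x\to0$,
\[
\Re w_*'(x)=\sum_{n\geq1}(-c_n)(1-\cos nx)\asymp|x|^{2-\nu},\qquad\Im w_*'(x)\sim-\kappa_*x .
\]
After integration, $|\Re w_*(x)|\asymp|x|^{3-\nu}$ and $\Im(w_*(0)-w_*(x))\asymp x^2$. This proves (3).

In the original variables, $|h|\leq2/L$, $|u|\leq C/(\mu\varepsilon^2L)$ with $C$ absolute, and the lifespan is at most $4\mu\varepsilon^2a_0$. We first choose $L$ large and then $a_0$ small. \qed

\section{Remarks on the assumptions}

The pressure is smaller than the viscous stress at the tip as soon as $\nu<1$. We use the smallness of $\nu$ mainly to compare the density with the profile $\ell_*$, for which the sign is known. We do not know whether Theorem \ref{main} holds for all $\nu<1$. For $\nu\geq1$ the pressure and the stress are expected to balance, and the singularity should be different. The symmetry of the solution and the absence of surface tension are also used in the proof.

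\section{Appendix: proof of Lemma \ref{sign}}

\underline{The pointwise inequality.} Fix $y$, $a$ and $\alpha$, and set
\[
D=s+Y^2,\qquad p=\frac{Y^2}D,\qquad e=\frac{y-(Y-\alpha)}Y .
\]
Along the trajectory, $Y-\alpha$ decreases and $Y$ increases with $\alpha$. Hence $e\geq0$ and $Y\geq y+a$. The left side of \eqref{cubic} is at most $(Y-\alpha)D$, and the right side is at least $sy$. So $y-(Y-\alpha)\leq yp$, and
\begin{equation}\label{ep}
0\leq e\leq p\leq1 .
\end{equation}
Differentiating \eqref{cubic} in $s$, we find
\[
D\p_sY=eY,\qquad\p_sD=1+2pe,\qquad D\p_se=-e-e^2,\qquad D\p_sp=p\big(2e(1-p)-1\big).
\]
Thus $(-\p_s)^j(Y/D)=YD^{-j-1}A_j(p,e)$, where the polynomials $A_j$ are given by $A_0=1$ and
\[
A_{j+1}=\big((j+1)(1+2pe)-e\big)A_j-D\p_sA_j .
\]
Since $D\geq\frac12(R^2+\alpha^2)$, integration in $\alpha$ gives $|\p_s^j\ell_*|\leq C_jR^{-2j}$. The first polynomials are
\begin{align*}
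A_1&=1+e(2p-1),\\
A_2&=2+e(12p-4)+e^2(12p^2-8p),\\
A_3&=6+e(72p-18)+e^2(180p^2-96p)+e^3(120p^3-100p^2+8p).
\end{align*}
By \eqref{ep},
\[
A_3\geq6-\max_{[0,1]}p(18-72p)-\max_{[0,1]}p^3(96-180p)-\max_{[0,1]}p^5(100-120p).
\]
The maxima are attained at $p=\frac18$, $\frac25$ and $\frac{25}{36}$. They are smaller than $1.13$, $1.54$ and $2.7$ respectively. So $A_3>0$, and $\p_s^3\ell_*<0$.

\underline{The sign of $I_*$.} For $\tau>0$, let
\[
N(a)=\int_{y>0}e^{i\xi}R^2\ell_*\,d\xi,\qquad M_\tau(a)=\int_{y>0}e^{i\tau\xi}y(y+2a)\ell_*\,d\xi .
\]
These are oscillatory integrals in $x$, to which polynomials in $x$ do not contribute. Since $|\p_x^j\ell_*|\leq C_jR^{-j}$, the functions $N$ and $M_1$ are bounded and decay rapidly as $a\to\infty$. By \eqref{transport}, $N'=M_1$. By scaling, $M_\tau(1)=\tau^{-4}M_1(\tau)$. Hence
\[
I_*=\int_0^\infty aM_1(a)\,da=\int_0^\infty\tau^5M_\tau(1)\,d\tau
=\int_0^\infty y(y+2)\int_0^\infty\tau^5e^{-\tau y}\,\hat\ell_*(\tau,y)\,d\tau\,dy .
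\]
Here $\hat\ell_*$ is the Fourier transform in $x$ of $\ell_*(\cdot,y,1)$. The last integral converges absolutely, because $|\hat\ell_*|\leq C_j\tau^{-j}(1+y)^{1-j}$ for $j\geq2$.

Let $\psi=\frac12\log(x^2+y^2)$. We have $\int_0^\infty\tau^{-1}e^{-\tau y}(1-\cos\tau x)\,d\tau=\psi-\log y$, so the inner integral equals $\int\psi\,\p_x^6\ell_*\,dx$. On even functions,
\[
\p_x^6=(\p_xx^{-1})^3\,x^6\,(x^{-1}\p_x)^3,\qquad x^{-1}\p_x=2\p_s,
\]
as one checks on monomials. We integrate by parts three times and use $\p_s^3\psi=(x^2+y^2)^{-3}$. We obtain
\[
I_*=-64\int_0^\infty\!\!\int_{\mathbb R}y(y+2)\,\frac{x^6}{(x^2+y^2)^3}\,\p_s^3\ell_*(x,y,1)\,dx\,dy>0 .\qed
\]

\end{document}
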